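# Generic non-existence of absolutely continuous invariant measures beyond the $C^1$ topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for small $\alpha>0$, a generic $C^{1+\alpha}$ diffeomorphism of a closed manifold has no absolutely continuous invariant probability measure. For non-invertible maps this fails in every Hölder class. For them we prove it when the derivative has modulus of continuity $(\log 1/t)^{-\gamma}$ with $\gamma<1$, and the threshold $1$ is sharp.

## 1. Results

Let $M$ be a closed Riemannian manifold of dimension $d$, with normalized volume $m$. An *acim* is an invariant probability measure absolutely continuous with respect to $m$. We write $Jf=|\det Df|$.

**Previous results.** Avila and Bochi [AB1] proved that a $C^1$-generic map, and hence a $C^1$-generic diffeomorphism, has no acim. This extended a theorem of Quas [Q] on expanding circle maps, for which [AB2] also excludes $\sigma$-finite measures. Avila and Bochi suggested that the result for diffeomorphisms might hold in higher topologies. This is classical on the circle and for Anosov diffeomorphisms [LS]. I know of no such result for general diffeomorphisms in dimension $d\ge2$.

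In the other direction, expanding maps with Dini continuous derivative have an acim [FJ]. Ounesli [O] constructed expanding circle maps that have an acim and any prescribed modulus of continuity of the derivative.

**New results.** A *modulus* is a continuous, increasing, concave function $\omega$ with $\omega(0)=0$. Let $c^{1,\omega}(M,M)$ be the closure of the smooth maps in the $C^{1,\omega}$ topology. For $\omega(t)=t^\alpha$, let $\mathrm{diff}^{1+\alpha}(M)$ be its open subset of diffeomorphisms. These "little Hölder" spaces are separable Baire spaces.

**Theorem A.** *Let $0<\alpha\le 10^{-12}d^{-4}$. The diffeomorphisms with no acim form a dense $G_\delta$ subset of $\mathrm{diff}^{1+\alpha}(M)$.*

**Theorem B.** *Suppose $\limsup_{t\to0}\omega(t)\log(1/t)=\infty$. The maps with no acim form a dense $G_\delta$ subset of $c^{1,\omega}(M,M)$.*

Theorem B applies to $\omega(t)=(\log 1/t)^{-\gamma}$ for $0<\gamma<1$. By [FJ], its conclusion fails for every $\gamma>1$, already on the circle. Having no acim is a $G_\delta$ condition in the $C^1$ topology (see §6), so Theorem B implies the theorem of [AB1] for closed manifolds.

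The exponent in Theorem A has not been optimized. Larger exponents, the non-separable Hölder spaces, and the endpoint $\gamma=1$ are not treated here.

**Outline of Theorem A.** If the theorem fails, an acim persists, almost unchanged, on an open set of diffeomorphisms. We perturb a smooth element of this set at random, at a small scale $\delta$.

- If derivatives stay roughly conformal for time $\delta^{-\beta}$, orbits keep meeting fresh noise. The logarithm of the Jacobian then diffuses, which is incompatible with the acim.
- Otherwise, noise at many scales turns the loss of conformality into a positive Lyapunov exponent. This forces slow recurrence, and the logarithm of the Jacobian again diffuses.

Working at a continuity point of a semicontinuous function is a standard device, familiar from the Mañé–Bochi theorem. Random perturbations are used to control close returns in [KH]. The heavy-tailed noise is suggested by Lloyd's Cauchy model of random operators. Theorem B is a quantitative form of the compression along towers in [AB1].

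**Results quoted.**

**(E)** For an acim of a $C^{1+\alpha}$ diffeomorphism, the entropy of almost every ergodic component equals the sum of its positive Lyapunov exponents. This is Pesin's formula [M] combined with Ruelle's inequality [R].

**(R)** Let $\nu$ be ergodic for a continuous map of a compact metric space, and let $R_n(x,\epsilon)$ be the first return time of $x$ to its $(n,\epsilon)$-Bowen ball. Then $\lim_{\epsilon\to0}\liminf_n\frac1n\log R_n(x,\epsilon)=h(\nu)$ almost everywhere [DW, V].

**(K)** A sum of $q$ independent real variables with densities at most $D$ lies in a given interval of length $K\ge1/D$ with probability at most $CDK/\sqrt q$. This is a case of the Kolmogorov–Rogozin inequality [P, Ch. III].

## 2. Preliminaries

Put
$$b=10^{-3},\qquad a=\frac b{10d},\qquad \beta=\frac{a^2}{1000d^2},\qquad T=\lfloor\delta^{-\beta}\rfloor,\qquad \Lambda=\delta^{-4a},$$
where $\delta$ is a sufficiently small power of $2$. Thus $T\le\Lambda$, and $\alpha\le\beta/10$ in Theorem A. Constants $C,c>0$ do not depend on $\delta$, and $o(1)$ refers to $\delta\to0$.

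Cover $M$ by finitely many closed coordinate balls $B_j$. The *blocks* $B_j\setminus\bigcup_{i<j}B_i$ partition $M$, and each has a chart defined on a neighbourhood of its closure.

For dyadic $r$, the *cells* of scale $r$ are the intersections of the blocks with half-open dyadic cubes of side $r$ in their charts. A *cube* is a cell that is a full dyadic cube. Its *core* consists of its points at distance at least $2r^{1+b}$ from its boundary. The complement of all cores has volume $O(r^b)$.

For each cube $Q$ fix a smooth $\chi_Q:M\to[0,1]$, supported in the interior of $Q$ and equal to $1$ at distance at least $r^{1+b}$ from $\partial Q$, with $\|D^j\chi_Q\|\le C_jr^{-j(1+b)}$.

### Kicked orbits

Let $F$ range over a $C^2$-bounded family of maps. Given $x$, write $z_t=F^tx$ and $A_t=DF^t(x)$. Say that $x$ is *regular up to* $j\le T$ if $A_0,\dots,A_j$ are invertible and
$$\|A_t\|\le\Lambda\quad(t\le j),\qquad \|A_{t+1}^{-1}\|\,\|A_t\|^2\le\Lambda\quad(t<j).$$

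At each $z_t$ choose the chart of any nearby block. The *time-$t$ coordinate* of a point $y$ near $z_t$ is $p=A_t^{-1}(y-z_t)$. In these coordinates $F$ becomes a map $\Phi_t$ with
$$\Phi_t(0)=0,\qquad \|D\Phi_t(p)-I\|\le C\Lambda|p|\quad\text{for }|p|\le2\Lambda^{-3}.\tag{1}$$

A *kicked orbit* is a sequence $y_0,y_0',y_1,y_1',\dots,y_j$ with $y_{t+1}=F(y_t')$. Let $p_t,p_t'$ be the time-$t$ coordinates of $y_t,y_t'$. The *kicks* are $k_t=p_t'-p_t$.

**Lemma 1.** *If $x$ is regular up to $j$ and $|p_0|+\sum|k_t|\le R\le\Lambda^{-3}$, then $|p_t|,|p_t'|\le2R$ and*
$$p_j=p_0+\sum_{t<j}k_t+O(\Lambda^2R^2),\qquad DF(y'_{j-1})\cdots DF(y_0')=A_j\bigl(I+O(\Lambda^2R)\bigr).$$

*Proof.* By induction and (1), each of the at most $\Lambda$ steps adds an error $O(\Lambda R^2)$. The product equals $A_jD\Phi_{j-1}(p'_{j-1})\cdots D\Phi_0(p_0')$. ∎

### Removing close regular returns

Let $Z=Z(F,\delta)$ be the set of $x$ such that, for some $1\le j\le T$, $x$ is regular up to $j$ and $\operatorname{dist}(F^jx,x)\le\delta^{1/2}$.

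**Lemma 2.** *For every smooth map $f$ there are smooth diffeomorphisms $u_\delta\to\mathrm{id}$ in $C^2$ such that $F=f\circ u_\delta$ satisfies $m(Z)\le C\delta^{b/10}$.*

*Proof.* Take a dyadic $\rho\asymp\delta^{1/10}$. On each cube $Q$ of scale $\rho$ put $u(y)=y+\chi_Q(y)v_Q$, where the $v_Q$ are independent and uniform in $[-\rho^3,\rho^3]^d$. Put $u=\mathrm{id}$ elsewhere. Then $u$ is $O(\rho^{1-2b})$-close to the identity in $C^2$.

Let $Z'$ be the set of $x$ such that, for some $t\le T$, $x$ is regular up to $t$, $\operatorname{dist}(F^tx,x)\le\Lambda\rho$, and $\|A_t-I\|\ge1/4$ in the block chart of $x$.

For fixed $t$, cover these points by $O(\Lambda^{4d})$ balls of radius $\Lambda^{-4}$ centred at such points. On each ball $DF^t=A_t+O(\Lambda^{-1})$, by Lemma 1. So some component of $F^ty-y$ has derivative at least $1/8$ in a fixed direction. The part of the ball where $\operatorname{dist}(F^ty,y)\le\Lambda\rho$ therefore has relative volume $O(\Lambda^5\rho)$. Hence $m(Z')\le C\Lambda^6\rho$ for every $u$.

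Now fix $j$, a point $x$ in the core of a cube $Q$, and all parameters except $v_Q$. Let $V$ be the set of values of $v_Q$ for which $x\notin Z'$, $x$ is regular up to $j$, and $\operatorname{dist}(F^jx,x)\le\delta^{1/2}$.

Let $v,v'\in V$, with corresponding diffeomorphisms $u,u'$. The orbit $y_t$ of $x$ under $f\circ u'$ is a kicked orbit of $F=f\circ u$, with $y_t'=u^{-1}u'(y_t)$. We claim that
$$k_t=\chi_Q(y_t)(I+E_t)(v'-v),\qquad\|E_t\|\le\tfrac12.$$
If this holds before time $t$, Lemma 1 puts $y_t$ within $C\Lambda^2\rho^3$ of $z_t$. A nonzero kick requires $y_t\in Q$. Then $\operatorname{dist}(z_t,x)\le\Lambda\rho$, so $\|A_t-I\|<1/4$ in the chart of $Q$. Since $Du=I+o(1)$, the claim follows.

As $\chi_Q\ge0$ and $\chi_Q(y_0)=1$, we have $|\sum k_t|\ge|v'-v|/2$. The error term in Lemma 1 is $O(\Lambda^4|v'-v|^2)=o(|v'-v|)$. Also $\|A_j-I\|<1/4$. Thus $|y_j-z_j|\ge c|v'-v|$, and so $\operatorname{diam}V\le C\delta^{1/2}$. Summing over $j$ gives
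$$\mathbb E\,m(Z)\le C\bigl(\rho^b+\Lambda^6\rho+T\delta^{1/2}\rho^{-3}\bigr)\le C\delta^{b/10}.\qquad∎$$

## 3. The random perturbations

In §§3–5, $f$ is a smooth diffeomorphism and $F$ is given by Lemma 2. Write $\kappa(A)=\|A\|\|A^{-1}\|$.

### Windows and active cubes

Let $i(x)$ be the largest $j\le T$ such that
$$\|A_t\|\le\delta^{-2a}\quad\text{and}\quad\kappa(A_t)\le(\delta\|A_t\|)^{-a}\qquad\text{for all }t\le j.\tag{2}$$
We call $[0,i(x)]$ the *window* of $x$. Within it, $\|A_{t+1}^{-1}\|\|A_t\|^2\le C\kappa(A_t)\|A_t\|\le C\delta^{-3a}$. So $x$ is regular up to $i(x)$.

For $l\ge0$, let $r_l$ be the largest power of $2$ not exceeding $\delta^{(1.01)^l}$, and put $\ell_l=\log(1/r_l)$. Cells of scale $r_l$ have *level* $l$. By (2),
$$t\le i(x),\quad\|A_t\|>r_l^a\quad\Longrightarrow\quad\|A_t^{-1}\|\le r_l^{-3a}.\tag{3}$$

We put no noise where a window contracts strongly. A level-$l$ cube is *active* if it meets none of the balls
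$$B\bigl(F^tx,\ \delta^{1/2}r_l^a\bigr),\qquad x\in M,\quad t\le i(x),\quad\|DF^t(x)\|\le r_l^a.$$

For each $t$, choose a maximal $\delta^{1/2}$-separated subset of the points $x$ appearing here. By Lemma 1, each inactive cube lies within $C\delta^{1/2}r_l^a$ of the $F^t$-image of one of these subsets. So the inactive level-$l$ cubes have total volume at most
$$CTr_l^{ad}\le Cr_l^{a/2}.\tag{4}$$
The active cubes depend only on $F$ and $\delta$.

### The noise

Let $S$ be a standard symmetric $\frac12$-stable random variable. It has bounded density, and $\mathbb P(|S|>K)\le CK^{-1/2}$. The densities $\pi_s$ of its convolution semigroup satisfy $\int_0^\infty\pi_s(z)\,ds=c|z|^{-1/2}$. Convolving with $\pi_{s_0}$ replaces $\int_0^\infty$ by $\int_{s_0}^\infty$, so
$$\mathbb E|z+wS|^{-1/2}\le|z|^{-1/2}\qquad(z,w\in\mathbb R).\tag{5}$$

Put $\sigma_l=r_l^{1+2b}$ and $w_l=r_l^{1+3b}$. On each active level-$l$ cube $Q$ define
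$$h_l(y)=y+\chi_Q(y)\bigl(v_Q+\xi_Q(y)\bigr),$$
$$\xi_Q(y)=\varepsilon_lw_l\sum_{p,q=1}^d\Bigl(c^Q_{pq}\sin\frac{y_q}{w_l}+\tilde c^Q_{pq}\cos\frac{y_q}{w_l}\Bigr)e_p,$$
and let $h_l=\mathrm{id}$ elsewhere. All parameters are independent. The vector $v_Q$ is uniform in $[-\sigma_l,\sigma_l]^d$. The *coefficients* $c^Q_{pq},\tilde c^Q_{pq}$ have the law of $S$ conditioned on $|S|\le K_l$.

We use two models.

- **Model I:** $\varepsilon_0=\delta^{\beta/3}$, $K_0=1$, and $h_l=\mathrm{id}$ for $l\ge1$.
- **Model II:** $\varepsilon_l=r_l^{6\beta}$ and $K_l=r_l^{-4\beta}$ for all $l\ge0$.

Set $h=h_0\circ h_1\circ\cdots$ and $g=F\circ h$.

In both models $\|Dh_l-I\|\le Cr_l^{\beta/3}$ and $\|D^2h_l\|\le Cr_l^{\beta/3}/w_l$. Hence the $C^{1+\beta/4}$ distances from the $h_l$ to the identity have sum $o(1)$. The finite compositions are bounded in $C^{1+\beta/4}$ and converge uniformly. By interpolation, $g\in\mathrm{diff}^{1+\alpha}(M)$, and $g\to f$ in $C^{1+\alpha}$ as $\delta\to0$, uniformly in the parameters.

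Each $h_l$ preserves the cells of level $l$. Considering the largest active cube containing a point $y$, we see that
$$\text{either }h(y)=y,\text{ or }y\text{ and }h(y)\text{ lie in a common active cube.}\tag{6}$$

Write $x_t=g^tx$ and $x^{(l)}=h_l\circ h_{l+1}\circ\cdots(x)$. We use three terms.

- The point $x$ is *$l$-interior* if it lies in the core of a level-$l$ cube and $|x^{(l)}-x^{(l+1)}|_\infty\le\sigma_l-w_l$.
- It is *$l$-live* if, in addition, that cube is active.
- A time $t<n$ is *$l$-free in $[0,n)$* if $x_t$ is $l$-live and its level-$l$ cube is visited at no other time in $[0,n)$.

If $x$ is in the core of an active level-$l$ cube $Q$, then $\chi_Q=1$ near $x^{(l+1)}$, and this point does not depend on $v_Q$. Since $|\xi_Q|_\infty\le w_l$ and $w_l/\sigma_l=r_l^b$, (4) gives
$$(\mathbb P\times m)\{\text{not $l$-interior}\}\le Cr_l^b,\qquad(\mathbb P\times m)\{\text{not $l$-live}\}\le Cr_l^{a/2}.\tag{7}$$

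### Orbits follow their windows

Fix a dyadic $r_*\asymp\delta^{2/3}$, and call the cells of this scale *base cells*. Let $0=\tau_0<\tau_1<\cdots$ be the times at which the $g$-orbit of $x$ visits the base cell of $x$; a visit that does not occur has time $\infty$. Let $X_\delta$ be the union of the cores of base cubes, minus $Z$. Then $m(X_\delta)\to1$.

**Lemma 3.** *In either model, for all parameters and all $x\in X_\delta$:*

1. *Up to time $i(x)$, the points $x_t,h(x_t)$ form a kicked orbit with $\sum|k_t|\le\delta^{0.9}$.*
2. *If $t\le i(x)$ and $x_t$ lies in an active level-$l$ cube, then $\|A_t^{-1}\|\le r_l^{-3a}$.*
3. *We have $\tau_1>i(x)$. An active cube visited during the window is visited only once in $[0,\tau_1)$.*

*Proof.* Let $t\le i(x)$, and let $y$ have time-$t$ coordinate of norm at most $\delta^{0.6}$. If $y$ lies in an active level-$l$ cube, then $\|A_t\|>r_l^a$, since otherwise $y\in B(z_t,\delta^{1/2}r_l^a)$. By (3), that cube has diameter at most $C\delta^{1-3a}$ in the time-$t$ coordinate.

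By (6) and (1), one step of $g$ or $g^{-1}$ along the window therefore changes the coordinate by at most $C\delta^{1-3a}$, as long as its norm is at most $\delta^{0.6}/2$. Since $CT\delta^{1-3a}<\delta^{0.9}$, parts 1 and 2 follow.

If $\tau_1\le i(x)$, then $\operatorname{dist}(F^{\tau_1}x,x)\le Cr_*+C\Lambda\delta^{0.9}<\delta^{1/2}$. This contradicts $x\notin Z$.

Finally, suppose $s\le i(x)$, $t>s$, and $x_s,x_t$ lie in the same active cube. The time-$s$ coordinate of $x_t$ has norm at most $2\delta^{0.9}$. Going back $s$ steps, $x_{t-s}$ is within $3\delta^{0.9}$ of $x$, and so lies in the base cube of $x$. Thus $t\ge t-s\ge\tau_1$. ∎

## 4. Probabilistic estimates

Derivatives along $g$-orbits are now written as matrices in the block charts. Put
$$\Gamma(A)=\log\frac{\|A\|}{|\det A|^{1/d}}\ \ge\ \frac1d\log\kappa(A)\ \ge\ 0,\qquad\Gamma(s,t)=\Gamma\bigl(Dg^{t-s}(x_s)\bigr).$$
Multiplying $A$ by a matrix with bounded norm and bounded inverse changes $\Gamma(A)$ by $O(1)$.

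Fix $x,n,l$. Call a level-$l$ cube *free* if it is visited at an $l$-free time in $[0,n)$. Let $\mathcal G_l$ be the $\sigma$-algebra generated by the points $x_t^{(k)}$, for $t<n$ and $k\ge0$, and by all parameters other than those of the free cubes.

**Lemma 4.** *Given $\mathcal G_l$, the coefficients of the free cubes are independent and have their original law.*

*Proof.* Fix a possible list of free times $t_Q$ and cubes $Q$, and fix all other parameters. On the event that this list occurs, replace the variables $v_Q$ by the displacements
$$u_Q=v_Q+\xi_Q\bigl(x_{t_Q}^{(l+1)}\bigr).$$

Given $u=(u_Q)$, construct an orbit by using the displacement $u_Q$ at time $t_Q$ and the fixed parameters everywhere else. This construction does not involve the coefficients of the listed cubes. Let $U$ be the set of $u$ for which it produces exactly the given list. In particular, for $u\in U$ no listed cube is visited at another time, and $|u_Q|_\infty\le\sigma_l-w_l$.

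For any values of the coefficients, the map $u\mapsto v$ is triangular with identity diagonal, because $x_{t_Q}^{(l+1)}$ depends only on earlier displacements. So it is injective and preserves Lebesgue measure. Since $|\xi_Q|_\infty\le w_l$, it maps $U$ into the support of $v$, and its image is exactly the set of $v$ for which the list occurs.

Thus, on this event, $u$ is uniform on $U$ and independent of the coefficients, which keep their law. All the points $x_t^{(k)}$ are functions of $u$. ∎

At a free time $t$ we have $Dh_l(x_t^{(l+1)})=I+E_t$, with
$$(E_t)_{pq}=\varepsilon_l(c_{pq}\cos\theta_q-\tilde c_{pq}\sin\theta_q)$$
for some $\mathcal G_l$-measurable angles $\theta_q$. Given $\mathcal G_l$, these entries are independent and have densities at most $C/\varepsilon_l$. Every other factor in the chain rule for $Dg^n(x)$ is $\mathcal G_l$-measurable.

**Lemma 5.** *Fix $x$ and a level $l$ used by the model.*

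*(a) For $K\ge1$, the probability that at least $q$ times are $l$-free in $[0,n)$ and $|\log Jg^n(x)|\le K$ is at most $CK/(\varepsilon_l\sqrt q)$.*

*(b) Let $t,n$ be random times such that each event $\{t=t_0,\ n=n_0\}$ is determined by $x_0,\dots,x_{n_0}$. For $\zeta>0$, the probability that $n<\infty$, that $t$ is $l$-free in $[0,n)$, and that*
$$\Gamma(0,n)<\Gamma(0,t)+\Gamma(t,n)-\log\frac1{\varepsilon_l\zeta}-C$$
*is at most $C\zeta$.*

*Proof.* (a) Given $\mathcal G_l$, $\log Jg^n(x)$ is a constant plus the independent terms $\log\det(I+E_t)$. Each has density at most $C/\varepsilon_l$, as one sees by varying $(E_t)_{11}$. Apply (K).

(b) Condition on the values of $t$ and $n$, on $\mathcal G_l$, and on the coefficients of the other free cubes. Then $Dg^n(x)=B(I+E_t)B'$, with $B,B'$ fixed, $\Gamma(B)=\Gamma(t,n)+O(1)$ and $\Gamma(B')=\Gamma(0,t)+O(1)$. Singular value decompositions give fixed unit vectors $e,e'$ such that
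$$\|B(I+E_t)B'\|\ge\|B\|\,\|B'\|\,|\langle e,(I+E_t)e'\rangle|.$$
The inner product has density at most $C/\varepsilon_l$, because some $|e_pe'_q|\ge1/d$. ∎

**Lemma 6.** *In Model II, almost surely, no acim of $g$ has a positive Lyapunov exponent on a set of positive measure.*

*Proof.* Put $n_l=\lfloor r_l^{-1/3}\rfloor$. Let $W_l$ be the set of $x$ such that at least $n_l/2$ times are $l$-free in $[0,n_l)$ and $|\log Jg^{n_l}(x)|\le l$. By Lemma 5(a), (7) and Borel–Cantelli, for almost every $g$ the following holds: $m$-almost every $x$ is $l$-live and outside $W_l$ for all large $l$.

Fix such a $g$. Suppose, after restricting to an invariant set, that $\nu$ is an acim whose top exponent $\lambda$ is positive almost everywhere.

Consider an ergodic component of $\nu$. Choose $p$ and $\epsilon'$ so that $y\mapsto\log^+\sup_{B(y,\epsilon')}\|Dg^p\|$ has integral less than $1.1\lambda p$. For almost every $x$, its Birkhoff averages along some residue class modulo $p$ converge to a limit less than $1.1\lambda p$. By the mean value inequality, for every $\epsilon>0$ and all large $n$, the ball $B(x,e^{-1.2\lambda n})$ lies in the $(n,\epsilon)$-Bowen ball of $x$.

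By (E), almost every component has entropy at least $\lambda$. By (R), for $\nu$-almost every $x$ and all small $r$, the return time of $x$ to $B(x,r)$ is therefore at least $r^{-2/3}$.

Hence the points that are not $l$-live, or that return to their level-$l$ cell within time $n_l$, have $\nu$-measure tending to $0$. In an orbit segment, the number of times sharing a cell with another time is at most twice the number of times followed by a later visit to the same cell. By invariance and Markov's inequality, at least $n_l/2$ times are $l$-free with $\nu$-probability tending to $1$.

If $\varphi$ is the density of $\nu$, then
$$Jg^n(x)=\varphi(x)/\varphi(g^nx)\qquad\nu\text{-almost everywhere}.\tag{8}$$
So the functions $\log Jg^n$ are tight under $\nu$. Thus $\nu(W_l)\to1$, contradicting $\nu\ll m$. ∎

Next we show that the noise of Model II does not undo the loss of conformality in a window. Let $\mathcal E(x)$ be the following event: for every $l$, each time $t<i(x)$ at which $x_t$ lies in an active level-$l$ cube is $l$-free in $[0,i(x))$.

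**Lemma 7.** *In Model II, let $x\in X_\delta$ and $i=i(x)$. Then $Jg^t(x)\asymp|\det A_t|$ for $t\le i$, and*
$$\mathbb P\bigl(\mathcal E(x)\text{ and }\Gamma(0,i)<\Gamma(A_i)-2\beta\ell_0\bigr)\le C\delta^{\beta/2}.$$

*Proof.* We have $\|Dh-I\|\le C\delta^{2\beta}$ and $T\delta^{2\beta}\to0$. The first assertion then follows from Lemmas 1 and 3.

Let $B_l$ be obtained from the chain rule for $Dg^i(x)$ by replacing each factor $Dh_k$ with $k\ge l$ by $I$, keeping all evaluation points. Then $B_l\to Dg^i(x)$. By Lemmas 1 and 3, $B_0=A_i(I+o(1))$.

Choose unit vectors $e,e'$, as measurable functions of $B_0$, with $\langle e,B_0e'\rangle=\|B_0\|$. Put $M_l=\langle e,B_le'\rangle/\|B_0\|$, so that $M_0=1$.

Both $\mathcal E(x)$ and $M_l$ are $\mathcal G_l$-measurable, where we take $n=i$. On $\mathcal E(x)$ and given $\mathcal G_l$, $M_{l+1}$ is a polynomial in at most $2d^2T$ coefficients of free cubes. It is affine in each of them, and its constant term is $M_l$.

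Integrate these coefficients one at a time, using Lemma 4 and (5). The truncation of $S$ costs a factor $1+Cr_l^{2\beta}$ each time. Hence
$$\mathbb E\bigl[1_{\mathcal E(x)}|M_{l+1}|^{-1/2}\bigr]\le\exp(CTr_l^{2\beta})\ \mathbb E\bigl[1_{\mathcal E(x)}|M_l|^{-1/2}\bigr].$$
Since $\sum_lTr_l^{2\beta}=o(1)$, Fatou's lemma gives $\mathbb E[1_{\mathcal E(x)}|M_\infty|^{-1/2}]\le2$. By Markov's inequality, $\|Dg^i(x)\|\ge\delta^\beta\|B_0\|$ on $\mathcal E(x)$, except with probability $2\delta^{\beta/2}$. The determinants are comparable, so the lemma follows. ∎

## 5. Proof of Theorem A

### Step 1. Reduction to a persistent acim

For a diffeomorphism $g$, the operator $U_g\psi=(Jg)^{1/2}\,\psi\circ g$ is unitary on $L^2(m)$ and strongly continuous in $g$. Let $\psi_g$ be the projection of $1$ onto its fixed space.

The square root of an invariant density is a fixed vector not orthogonal to $1$. Conversely, if $\psi_g\ne0$, then $\mu_g=\psi_g^2m/\|\psi_g\|^2$ is an acim. So $g$ has no acim exactly when $\psi_g=0$.

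By the mean ergodic theorem, $\|\psi_g\|=\inf_n\|\frac1n\sum_{j<n}U_g^j1\|$. This function of $g$ is upper semicontinuous. Its zero set is a $G_\delta$, and its continuity points are residual. It suffices to show that it vanishes at every continuity point.

Suppose $f_0$ is a continuity point with $\psi=\psi_{f_0}\ne0$. If $g\to f_0$, every weak limit $\psi'$ of $\psi_g$ is fixed by $U_{f_0}$, so
$$\langle\psi',\psi\rangle=\langle\psi',1\rangle=\lim\|\psi_g\|^2=\|\psi\|^2.$$
It follows that $\psi_g\to\psi$ in norm.

Put $\mu=\mu_{f_0}$ and $\eta=10^{-4}$. There is then an open neighbourhood $\mathcal U$ of $f_0$ such that
$$|\mu_g(E)-\mu(E)|\le\eta\qquad\text{for all }g\in\mathcal U\text{ and all Borel }E.\tag{9}$$
Take a smooth $f\in\mathcal U$. For small $\delta$, all the maps $g$ of §3 lie in $\mathcal U$. As $\mu\ll m$ is fixed, events of $(\mathbb P\times m)$-measure $o(1)$ have $(\mathbb P\times\mu)$-measure $o(1)$.

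### Step 2. Most windows end by loss of conformality

Use Model I. Choose $H\ge1$ so that $m(E)\le1/H$ implies $\mu(E)\le\eta$. By (9), the density of $\mu_g$ lies in $[\eta,H]$ outside a set of $\mu_g$-measure $3\eta$. By (8),
$$\mu_g\{|\log Jg^T|>K\}\le6\eta,\qquad K=\log(H/\eta).$$

By (7) and (9), the points that are not $0$-live have expected $\mu_g$-measure at most $\eta+o(1)$. By invariance, the points with fewer than $T/2$ such live times in $[0,T)$ have expected $\mu_g$-measure at most $2\eta+o(1)$. The union of these two exceptional sets thus has expected $\mu$-measure at most $9\eta+o(1)$.

Let $x\in X_\delta$ have $i(x)=T$. By Lemma 3, every $0$-live time is $0$-free in $[0,T)$. Since $\varepsilon_0\sqrt T\to\infty$, Lemma 5(a) shows that $x$ is exceptional with probability $1-o(1)$, uniformly in $x$. Therefore
$$\mu\{i(x)=T\}\le9\eta+o(1).$$

If $i=i(x)<T$, one inequality in (2) fails at time $i+1$. If the first fails, then $\|A_i\|\ge c\delta^{-2a}$ and $\kappa(A_i)\le\delta^{-a}$, so $JF^i(x)\ge c\delta^{-ad}$. Because $\int JF^t\,dm=1$, such points have volume $O(T\delta^{ad})=o(1)$.

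Consequently, outside a set of $\mu$-measure $9\eta+o(1)$, we have

**(G1)** $x\in X_\delta$ and $\kappa(A_i)\ge cs^{-a}$, where $i=i(x)$ and $s=\delta\|A_i\|\le\delta^{1-2a}$.

This statement concerns only $F$. From now on we use Model II.

### Step 3. Good points

Let $l(x)$ be the least $l$ with $r_l^{a/4}\le s^{3d}$. Then
$$\ell_{l(x)}\le(13d/a)\log(1/s).\tag{10}$$
Call $x$ *good* for $g$ if it satisfies (G1) and the four conditions below, and *bad* otherwise.

**(G2)** For all $l\ge0$ and $t\le T$, the point $x_t$ is $l$-interior if $Jg^t(x)\ge r_l^{b/2}$, and $l$-live if $Jg^t(x)\ge r_l^{a/4}$. In particular, $x$ is $l$-live for every $l$.

**(G3)** For every $l$, the first return of $x$ to its level-$l$ cell, if there is one, is not in the level-$(l+1)$ cell of $x$.

**(G4)** Whenever $0<j<k$, $\tau_k<\infty$ and $\tau_j$ is $l$-free in $[0,\tau_k)$,
$$\Gamma(0,\tau_k)\ge\Gamma(0,\tau_j)+\Gamma(\tau_j,\tau_k)-13\beta\ell_l-3\log k.$$
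Also, if $\tau_1<\infty$ and $i$ is $l(x)$-free in $[0,\tau_1)$, then $\Gamma(0,\tau_1)\ge\Gamma(0,i)-13\beta\ell_{l(x)}$.

**(G5)** If $\mathcal E(x)$ holds, then $\Gamma(0,i)\ge\Gamma(A_i)-2\beta\ell_0$.

Each of (G2)–(G5) fails with $(\mathbb P\times m)$-measure $o(1)$, as we now check.

For (G2), change of variables gives $m\{x:g^tx\in E,\ Jg^t(x)\ge\theta\}\le m(E)/\theta$ for every $g$ and $E$. By (7), the failure probability is at most $CT\sum_lr_l^{a/4}=o(1)$.

For (G3), fix an active level-$l$ cube $Q$ and all parameters except $v_Q$. Outside $Q$, the map $g$ does not depend on $v_Q$. So the first return of $x\in Q$ to $Q$ is $\Psi(x^{(l)})$, for a partially defined map $\Psi$ independent of $v_Q$.

For $x$ in the core, $x^{(l)}\in Q$ has density at most $\sigma_l^{-d}$. For each $z\in Q$, the points $x$ in the level-$(l+1)$ cell of $\Psi(z)$ have volume $O(r_{l+1}^d)$. By Fubini, the failures in the core of $Q$ have measure at most $C(r_{l+1}/\sigma_l)^dm(Q)\le Cr_l^bm(Q)$. Sum over $Q$ and $l$, and use (7) for the remaining points.

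For (G4), apply Lemma 5(b) with $\zeta=\varepsilon_lk^{-3}$ and sum over $j,k,l$. For its last assertion take $\zeta=\varepsilon_{l(x)}$. For (G5), apply Lemma 7.

By (9), with positive probability
$$\mu_g\{\text{bad points}\}\le11\eta<1/400.\tag{11}$$
Fix a $g$ satisfying both (11) and the conclusion of Lemma 6. We will show that $\mu_g$ has a positive exponent on a set of positive measure.

### Step 4. Each good return produces a gain

*If $x$ is good and $\tau_1<\infty$, then*
$$\Gamma(0,\tau_1)\ge\frac a{2d}\,\ell_0.\tag{12}$$

Suppose $t<i$ and $x_t$ lies in an active level-$l$ cube. Lemmas 3 and 7 give $Jg^t(x)\ge cr_l^{3ad}\ge r_l^{b/2}$. So $x_t$ is $l$-live by (G2), and $t$ is $l$-free by Lemma 3. Hence $\mathcal E(x)$ holds.

By (2), $\|A_i^{-1}\|\le s^{-2}$, so $Jg^i(x)\ge s^{3d}\ge r_{l(x)}^{a/4}$. By (G2) and Lemma 3, the time $i$ is $l(x)$-free in $[0,\tau_1)$. Combining (G4), (G5), (G1) and (10),
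$$\Gamma(0,\tau_1)\ge\Bigl(\frac ad-\frac{169\beta d}a\Bigr)\log\frac1s-2\beta\ell_0-C.$$
The bracket equals $0.831a/d$, and $\log(1/s)\ge(1-2a)\ell_0$. This proves (12).

### Step 5. Finding an isolated visit

*Let $y_0,\dots,y_{k-1}$, with $k\ge2$, be consecutive visits of an orbit to a base cell. Suppose at most $k/100$ of them are bad, and put $L=\lfloor50\log k\rfloor$. Then some $y_j$ with $k/3\le j\le2k/3$ is good and is the only one of these visits in its level-$L$ cell.*

Let $N_l(j)$ be the number of these visits in the level-$l$ cell of $y_j$. Let $q_l$ be the number of good visits followed, within the list, by a later visit to the same level-$l$ cell. The sequence $q_l$ is nonincreasing.

Consider a level-$l$ cell with $N$ visits, of which $q$ are counted by $q_l$. By (G3), at least $q$ pairs of successive visits to this cell lie in different level-$(l+1)$ cells. Each visit belongs to at most two such pairs. So each subcell receives at most $N-q/2$ visits, and the sum of $\log(N_l(j)/N_{l+1}(j))$ over the cell is at least $q/2$.

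Summing over cells and telescoping in $l$ gives
$$(L+1)q_L\le\sum_{l\le L}q_l\le2k\log k.$$
Thus $q_L\le k/25$. Counting bad visits too, at most $k/20$ visits are followed by another in the same level-$L$ cell. So at most $k/10$ visits share their cell, and at most $0.11k$ either share their cell or are bad. The interval $[k/3,2k/3]$ contains at least $k/4$ integers, which proves the claim.

### Step 6. A positive exponent

The map sending each point to its first return to its own base cell preserves $\mu_g$, and $\tau_1$ is integrable by Kac's formula. By (11), the ergodic theorem and Markov's inequality, there is a set of positive $\mu_g$-measure of good points $x$ for which bad visits have limiting frequency below $1/200$ and $\tau_k/k$ has a finite limit.

Take such an $x$ and a large $k$. Start from the segment of visits with indices $0,\dots,k-1$. Whenever a segment has length $k'\ge2$ and at most $k'/100$ bad visits, cut it just before the visit given by Step 5. Repeat as long as possible.

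Every segment begins with a good point. The cut visit is good, hence $L$-live. It is $L$-free in the corresponding time interval, since its level-$L$ cell lies in the base cell. We may therefore apply (G4) at the first point of the segment. Since $50\log1.01<1/2$, the loss at this cut is at most
$$13\beta\ell_L+3\log k'\le14\beta\ell_0\sqrt{k'}.$$

Charge this loss equally to the $k'$ indices of the segment. The cut segments containing a given index have lengths at least $2$, and these lengths grow by factors of at least $3/2$. So each index is charged at most
$$14\beta\ell_0\,2^{-1/2}\sum_{j\ge0}(2/3)^{j/2}\le56\beta\ell_0.$$

Final segments of length at least $2$ have a proportion of bad visits above $1/100$, so their total length is at most $k/2$. Hence at least $k/2$ final segments are single good visits. By (12) and $\Gamma\ge0$,
$$\Gamma(0,\tau_k)\ge\Bigl(\frac a{4d}-56\beta\Bigr)\ell_0k.$$

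The bracket is positive, so $\limsup_n\Gamma(0,n)/n>0$. On the other hand, $\frac1n\log Jg^n\to0$ almost everywhere, by (8) and the ergodic theorem. The top Lyapunov exponent is therefore positive on a set of positive $\mu_g$-measure. This contradicts Lemma 6 and proves Theorem A. ∎

## 6. Proof of Theorem B

Let $\mathcal V_\eta$ be the set of $C^1$ maps $g$ for which there are compact sets $K_1,K_2$ and integers $n_1,n_2\ge0$ with
$$m\bigl(M\setminus(K_1\cup K_2)\bigr)+m(g^{n_1}K_1)+m(g^{n_2}K_2)<\eta.$$
This set is $C^0$-open.

An invariant measure satisfies $\nu(K)\le\nu(g^nK)$, so a map in every $\mathcal V_\eta$ has no acim. The converse is [AB1, Lemma 1]: if a $C^1$ map has no acim, then for every $\epsilon>0$ there are a compact $K$ and an $n$ with $m(K)>1-\epsilon$ and $m(g^nK)<\epsilon$.

It therefore suffices to fix a smooth $f$ and a small $\eta>0$, and to approximate $f$ in $C^{1,\omega}$ by smooth maps in $\mathcal V_{C_M\eta}$. Here $C_M$ depends only on $M$.

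**Distinct cubes.** Let $n$ be large, take a dyadic $\delta\asymp e^{-Bn}$ with $B$ a large constant, and let $F$ be given by Lemma 2. Put $X=\{JF^n\ge e^{-n}\}$.

For $x\in X$ and $0\le s\le t\le n$, the map $DF^{t-s}(F^sx)$ and its inverse have norm at most $e^{Cn}$, with $C$ independent of $B$. The $C^2$ norm of $F^s$ is also at most $e^{Cn}$. So $F^s$ is injective on balls of radius $e^{-Cn}$ around points of $X$, after enlarging $C$. Covering $X$ by such balls gives
$$m\{x\in X:F^sx\in E\}\le e^{Cn}m(E),$$
again with $C$ independent of $B$.

Take $E$ to be the union of $Z$ and the complement of the cores of scale $\delta$. For large $B$ we have $n\le T$, and $F^sx$ is regular up to $n-s$ for all $x\in X$. It follows that, outside a subset of $X$ of volume $o(1)$, the points $x,Fx,\dots,F^nx$ lie in the cores of distinct cubes of scale $\delta$. Fix such a $B$.

**A phase function.** Put $k=\lfloor\eta^2n\rfloor$, and mark each cube independently with probability $1/(\eta n)$. An orbit as above first meets a marked cube at a time in $[k,n]$ with probability at least $1-\eta-e^{-1/\eta}$. Fix a marking for which this happens on a set $X'\subset X$ of such points, with $m(X\setminus X')\le3\eta$.

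Let $Y=\bigcup_{t\le k}F^tX'$. On the $\varrho$-neighbourhood of $Y$, where $\varrho=e^{-Cn}$ with $C$ large, the first entrance time $e(y)\ge0$ to a marked cube is locally constant. Let $\Theta(y)$ be the first coordinate of $F^{e(y)}y$. Then $\Theta\circ F=\Theta$ within distance $c\varrho$ of $F^tx$, for $x\in X'$ and $t<k$.

Choose a cutoff $\chi$ supported in this neighbourhood and equal to $1$ on the $\varrho/2$-neighbourhood of $Y$. Put $V=\chi\nabla\Theta/|\nabla\Theta|^2$. The quantities $\|\Theta\|_{C^3}$ and $|\nabla\Theta|^{-1}$ are at most $e^{Cn}$, and we may choose $\chi$ so that $\|V\|_{C^2}\le e^{Cn}$.

**Compression.** Choose $L=L(\eta)$ so that the time-$L$ map of $\dot\theta=-\sin\theta$ sends every point at distance at least $\eta$ from $\pi+2\pi\mathbb Z$ to within $\eta/2$ of $2\pi\mathbb Z$. Put $\zeta=e^{-B'n}$, with $B'$ much larger than the preceding exponents, and define
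$$h(y)=\exp_y\Bigl(-\frac{L\zeta}k\,\sin\frac{\Theta(y)}\zeta\;V(y)\Bigr),\qquad g=F\circ h.$$
Here $h$ is the identity off the support of $V$.

The $C^1$ distance from $g$ to $F$ is $O(1/n)$, and their $C^2$ distance is at most $e^{C'n}$ for some $C'$. By concavity of $\omega$, their $C^{1,\omega}$ distance is
$$O\bigl(1/(n\,\omega(t_n))\bigr),\qquad t_n=e^{-C'n}/n.$$
By the hypothesis on $\omega$ and its monotonicity, this tends to $0$ along a subsequence. Since $F\to f$ in $C^2$, we get $g\to f$ in $C^{1,\omega}$ along that subsequence.

For all $x$ and all $t\le n$, we have $\operatorname{dist}(g^tx,F^tx)\le\zeta e^{Cn}$, with $C$ independent of $B'$. So for $x\in X'$, the phases $\theta_t=\Theta(g^tx)/\zeta$ satisfy
$$\theta_{t+1}=\theta_t-\frac Lk\sin\theta_t+O(\zeta e^{Cn})\qquad(t<k).$$
This is Euler's scheme for the flow above, with exponentially small errors. Thus, for large $n$, if $\theta_0$ is at distance at least $\eta$ from $\pi+2\pi\mathbb Z$, then $\theta_k$ is within $\eta$ of $2\pi\mathbb Z$.

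On balls of radius $\sqrt\zeta$ near $Y$, the function $\Theta/\zeta$ has almost constant gradient and runs through many periods. Cover the $\varrho/2$-neighbourhood of $Y$ by such balls with bounded overlap. The points of this neighbourhood where $\Theta/\zeta$ is within $\eta$ of $\pi\mathbb Z$ then have volume at most $C_M\eta$. Hence there is a compact $K_1\subset X'$ with
$$m(X\setminus K_1)+m(g^kK_1)\le C_M\eta.$$

Finally, for $x\notin X$,
$$Jg^n(x)\le\bigl(1+O(1/n)\bigr)^n\bigl(e^{-n}+\zeta e^{Cn}\bigr)=o(1).$$
Choose a compact $K_2\subset M\setminus X$ missing at most $\eta$ of its volume. Then $m(g^nK_2)=o(1)$. After enlarging $C_M$, we have $g\in\mathcal V_{C_M\eta}$. ∎
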